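# The multidimensional polynomial Szemerédi theorem in the primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every relatively dense subset of $\mathbb P^d$ contains every configuration $x+P_1(y),\dots,x+P_k(y)$, where the $P_j:\mathbb Z\to\mathbb Z^d$ are arbitrary polynomial maps vanishing at $0$. The parameter $y$ can be taken of polylogarithmic size. This settles a conjecture of Lott, Magyar, Petridis and Pintz. The proof uses only the Bergelson–Leibman theorem and an upper-bound sieve.

## 1. Introduction

Write $[n]=\{1,\dots,n\}$, and let $\mathbb P_X$ be the set of primes up to $X$. Throughout, $P_1,\dots,P_k:\mathbb Z\to\mathbb Z^d$ are distinct polynomial maps with integer coefficients and $P_j(0)=0$. Bergelson and Leibman [BL] proved that dense subsets of $\mathbb Z^d$ contain configurations $x+P_1(y),\dots,x+P_k(y)$ with $y\ge1$. We prove the analogue for the primes.

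**Theorem 1.** For every $\delta>0$ there are $L$ and $X_0$, depending only on $\delta$ and the $P_j$, with the following property. If $X\ge X_0$ and $A\subseteq\mathbb P_X^d$ has $|A|\ge\delta|\mathbb P_X|^d$, then $A$ contains $k$ distinct points
$$x+P_1(y),\ \dots,\ x+P_k(y)$$
with $x\in\mathbb Z^d$, $y\in\mathbb Z$ and $1\le y\le(\log X)^L$.

### Previous results

- For $d=1$, the linear case is the Green–Tao theorem [GT1]. Tao and Ziegler proved the polynomial case [TZ1], and later obtained polylogarithmic $y$ [TZ2].
- For linear maps in any dimension, without the polylogarithmic bound, the result is due to Cook–Magyar–Titichetrakun [CMT], Tao–Ziegler [TZ3] and Fox–Zhao [FZ]. Fox and Zhao observed that the polynomial case would follow from the Bateman–Horn conjecture.
- Lott, Magyar, Petridis and Pintz [LMPP] proved Theorem 1 for maps $P_j(y)=Q_j(y)v_j$ in *general position*. This means that, for $i\ne j$, all $d$ coordinates of $P_i-P_j$ have the same degree. In that case their $L$ is independent of $\delta$.

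General position excludes, for example, all the polynomial corners $(x_1,x_2)$, $(x_1+y,x_2)$, $(x_1,x_2+y^j)$. The authors of [LMPP] conjecture that the hypothesis can be removed, at least without the bound on $y$. They note that the method of [FZ] would need out-of-reach cases of Bateman–Horn to handle either unequal degrees or small $y$.

Theorem 1 proves the conjecture and keeps a polylogarithmic bound. To my knowledge that bound is new even for ordinary corners. Our $L$ depends on $\delta$, as in [TZ2]. Some power of $\log X$ is necessary already for $d=1$ [TZ2].

We prove a more general statement.

**Theorem 2.** Fix $\gamma,\delta>0$ and a set $\mathcal T$ of $r\ge1$ integers. Let $\mathcal R_X$ be the set of $n\in[X]$ such that no $n+\tau$, $\tau\in\mathcal T$, is divisible by a prime $p\le X^\gamma$. The conclusion of Theorem 1 holds for all $A\subseteq\mathcal R_X^d$ with $|A|\ge\delta(X/\log^rX)^d$, where $L$ and $X_0$ may also depend on $\gamma$ and $\mathcal T$.

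Theorem 1 follows by taking $\mathcal T=\{0\}$ and $\gamma=1/2$, and discarding the points with a coordinate at most $\sqrt X$. With $\mathcal T=\{0,2\}$, Theorem 2 also applies to the $\gg X/\log^2X$ primes supplied by Chen's theorem, for which $p+2$ has at most two prime factors, each exceeding $X^{1/10}$.

### The method

Our form of Green–Tao transference resembles that used by Henriot [He]. There, a correlation estimate for sieve weights, uniform in the shifts, is fed into a generalised von Neumann theorem, with no separate "correlation condition". A counting theorem for dense sets is then applied to a set extracted from a model function.

This cannot be applied directly to $A$, because a product of sieve weights is not pseudorandom on $\mathbb Z^d$. The alternative in [FZ] is to sample a large product grid and apply the dense theorem inside it. With sieve weights that is circular: a larger grid needs a sieve in which the primes are sparser, and this calls for a larger grid.

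We break the circle by applying transference to the cells of a regularity partition of $A$. These cells are one-dimensional sets. A first use of the Bergelson–Leibman theorem gives many grids, consisting entirely of prime points, that meet only product cells in which $A$ has density at least $\delta/2$. Regularity is too weak to count configurations, but it does control any *single point* of such a grid. So $A$ has density at least $\delta/4$ in one of the grids, however much the sieve loses. A second use of the Bergelson–Leibman theorem finishes the proof.

This new argument is in Section 4. Sections 3 and 5 adapt known methods, and we give proofs of the versions we need.

## 2. A relative theorem

All objects depend on an index tending to infinity, unless they are called *fixed*. Implied constants may depend on fixed objects. Let $N\to\infty$ and $G=\mathbb Z/N\mathbb Z$. Let $W,H,S,M$ be positive integers with
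$$W\le H,\qquad \frac{\log H}{\log\log N}\to\infty,\qquad \frac{\log S}{\log H}\to\infty,\qquad M=S^2=N^{o(1)}.\tag{1}$$

A *parameter* is a random variable uniform on one of $[H]$, $[S]$, $[M]$. Different parameters are independent. In averages, $y$ and $y'$ range over $[M]$. A *form* is a fixed integer polynomial in the symbol $W$ and finitely many parameters. Forms are compared as formal polynomials.

**Definition.** A function $\nu:G\to[0,\infty)$ is *$m$-pseudorandom* if:

- **(a)** $\mathbb E\,\nu^j\le(\log N)^{O_j(1)}$ for every fixed $j$;
- **(b)** for any distinct forms $q_1,\dots,q_l$ with $l\le m$, the random variable $\mathbb E_{x\in G}\prod_i\nu(x+q_i)$ tends to $1$ in $L^j$ for every fixed $j$.

By Hölder's inequality, any fixed product of random variables as in (b) also tends to $1$ in every $L^j$. If $\nu$ is $m$-pseudorandom, then so is $(1+\nu)/2$.

Call a nonempty set $B\subseteq G$ *admissible* if for every fixed $m$ there are a fixed $\rho>0$ and an $m$-pseudorandom $\nu$ with
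$$\rho\,\frac N{|B|}\,1_B\le\nu .$$
The constant $\rho$ may decay arbitrarily fast with $m$.

**Theorem 3.** Fix $\delta>0$ and the $P_j$. Let $B_1,\dots,B_d$ be admissible, and let $A\subseteq B_1\times\dots\times B_d$ have relative density at least $\delta$. For all large values of the index there are $x\in A$ and a positive integer $y=O(M)$ such that $x+P_j(Wy)/W\in A$ for all $j$.

We use the Bergelson–Leibman theorem in its usual finitary form.

**Theorem BL** [BL]. Let $Q_1,\dots,Q_l:\mathbb Z\to\mathbb Z^n$ be integer polynomial maps vanishing at $0$, and let $\beta>0$. There is $K$ such that every subset of $[K]^n$ of density at least $\beta$ contains $b,\,b+Q_1(t),\dots,b+Q_l(t)$ for some $b$ and some $t\in[K]$.

Let $D\ge1$ bound the degrees of the $P_j$. For $a\in\mathbb Z^D$ put
$$\pi_a(y)=\sum_{e=1}^D a(e)\,W^{e-1}y^e .$$
For an integer $d\times D$ matrix $\mathbf a$ with rows $a_1,\dots,a_d$, put $\pi_{\mathbf a}=(\pi_{a_1},\dots,\pi_{a_d})$. Let $t*\mathbf a$ be obtained by multiplying the $e$-th column of $\mathbf a$ by $t^e$. Then
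$$\pi_{\mathbf b+t*\mathbf a}(y)=\pi_{\mathbf b}(y)+\pi_{\mathbf a}(ty).\tag{2}$$
If $\mathbf p_j$ is the coefficient matrix of $P_j$, then $\pi_{\mathbf p_j}(y)=P_j(Wy)/W$.

For a fixed finite $\Gamma\subset\mathbb Z^D$, the *grid at* $(x,y)\in G^d\times[M]$ is the family $(x+\pi_{\mathbf a}(y))_{\mathbf a\in\Gamma^d}$. The next lemma is Varnavides' averaging argument.

**Lemma 4.** For fixed $\Gamma$ and $\beta>0$ there is a fixed $c>0$ such that every $Y\subseteq G^d$ of density at least $\beta$ contains the grid at $(x,y)$ for a proportion at least $c$ of the pairs $(x,y)$, once the index is large.

*Proof.* Take $K'$ from Theorem BL for density $\beta/2$ and the maps $t\mapsto t*\mathbf a$, $\mathbf a\in\Gamma^d$. For each $y\le M/K'$, the set
$$\{\mathbf b\in[K']^{d\times D}:x+\pi_{\mathbf b}(y)\in Y\}$$
has density at least $\beta/2$ for a proportion at least $\beta/2$ of the $x$. For such $(x,y)$, Theorem BL and (2) give $(\mathbf b,t)$ such that $Y$ contains the grid at $(x+\pi_{\mathbf b}(y),ty)$. There are at most $(K')^{dD+1}$ choices of $(\mathbf b,t)$, and for each of them the map $(x,y)\mapsto(x+\pi_{\mathbf b}(y),ty)$ is injective. ∎

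## 3. Transference for colourings in one dimension

**Proposition 5.** Let $\Pi\subset\mathbb Z[W,y]$ be a fixed finite set of polynomials vanishing at $y=0$. There is $m$, depending only on $\Pi$, with the following property. Let $\nu$ be $m$-pseudorandom, let $J$ be fixed, and let $f_1,\dots,f_J\ge0$ satisfy $\sum_jf_j\le\nu$. Then there are $g_1,\dots,g_J\ge0$ with $\sum_jg_j\le1$ and $\mathbb Eg_j=\mathbb Ef_j+o(1)$ such that, for every $\chi:\Pi\to[J]$,
$$\mathbb E_y\Big|\mathbb E_x\prod_{p\in\Pi}f_{\chi(p)}(x+p(y))-\mathbb E_x\prod_{p\in\Pi}g_{\chi(p)}(x+p(y))\Big|=o(1).$$

We will need both that $m$ is independent of $J$ and that the absolute value is inside the average over $y$. The proof follows [TZ1, TZ2]. It uses the minimax argument of [Go, RTTV] and the densification method of [CFZ].

A *direction list* is a tuple $\mathbf v=(v_1,\dots,v_s)$ of nonzero forms in $W$ and a tuple $h$ of parameters of range $[H]$. For real functions $f_\omega$ on $G$, indexed by $\omega\in\{0,1\}^s$ and allowed to depend on $h$, put
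$$\langle(f_\omega)\rangle_{\mathbf v}=\mathbb E_{h,n,x}\prod_\omega f_\omega\Big(x+\sum_iv_in_i^{\omega_i}\Big),\qquad \|f\|_{\mathbf v}=\langle(f,\dots,f)\rangle_{\mathbf v}^{1/2^s},$$
where the parameters $n_i^0,n_i^1$ have range $[S]$. The Gowers–Cauchy–Schwarz inequality [GT2, Appendix B] in $n$, followed by Hölder's inequality in $(h,x)$, gives
$$|\langle(f_\omega)\rangle_{\mathbf v}|\le\prod_\omega\|f_\omega\|_{\mathbf v}.\tag{3}$$
For any further direction $v'$, the inequality $(\mathbb E_xF)^2\le\mathbb E_x(\mathbb E_{n'}F(x+v'n'))^2$ gives
$$\mathbb E_{h,n}\Big|\mathbb E_x\prod_\omega f\Big(x+\sum_iv_in_i^{\omega_i}\Big)\Big|\le\|f\|_{(\mathbf v,v')}^{2^s}.\tag{4}$$
In particular, adding directions can only increase $\|f\|_{\mathbf v}$. If $\nu$ is $2^s$-pseudorandom, then (b) gives $\|\nu\|_{\mathbf v}=1+o(1)$ and $\|\nu-1\|_{\mathbf v}=o(1)$.

**Lemma 6.** There are $m$ and a direction list $\mathbf v$, depending only on $\Pi$, with the following property. Suppose that $\nu$ is $m$-pseudorandom, that $|f_p|\le\nu$ for all $p\in\Pi$, and that $\|f_{p_0}\|_{\mathbf v}=o(1)$ for some $p_0\in\Pi$. Then
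$$\mathbb E_y\Big|\mathbb E_x\prod_{p\in\Pi}f_p(x+p(y))\Big|=o(1).$$

*Proof.* It suffices to treat one $p_0$, since we can concatenate the resulting lists. Put $f=f_{p_0}$. Degrees refer to $y$, and $q\sim q'$ means that $q-q'$ does not involve $y$. We consider averages
$$I=\mathbb E_{t,y}\,\alpha(t,y)\,\mathbb E_x\prod_{q\in\mathcal Q}f_q(x+q).$$
Here $t$ is a tuple of parameters, $\alpha$ is defined for all integers $y$ and has $|\alpha|\le1$, $\mathcal Q$ is a finite set of forms, and $|f_q|\le\nu$. The quantity to be bounded is such an average, with $\alpha$ a sign.

*The step at $q_*\in\mathcal Q$.* Translate $x$ by $-q_*$, and put
$$\Omega=\prod_{q\sim q_*}\nu(x+q-q_*),\qquad U(y)=\alpha(t,y)\prod_{q\not\sim q_*}f_q\big(x+(q-q_*)(y)\big).$$
Replace $y$ by $y+u$, where $u$ is a new parameter of range $[H]$ or $[S]$. By (a) and Hölder's inequality, this changes $I$ by at most $(S/M)(\log N)^{O(1)}=o(1)$. Since $\mathbb E\,\Omega=1+o(1)$, Cauchy–Schwarz gives
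$$|I|\le(1+o(1))\sqrt{I'}+o(1),\qquad I'=\mathbb E_{t,y,u,u',x}\,\Omega\,U(y+u)\,U(y+u').$$
So it suffices to show that $I'=o(1)$.

The average $I'$ has the same shape as $I$. For each $q\sim q_*$ it has the form $q-q_*$, carrying the function $\nu$. For each other $q$ it has two *copies*, $(q-q_*)(y+u)$ and $(q-q_*)(y+u')$, carrying $f_q$. All these forms are distinct.

Initially, call all forms *active*. After a step, the forms in $\Omega$ are *passive*, and copies inherit their status. Passive forms therefore always carry $\nu$.

We also track an active form $q_0$ carrying $f$, initially $p_0$. We step only at active forms $q_*\not\sim q_0$, and we replace $q_0$ by its first copy. Setting $u=u'=0$ shows:

> (∗) A form equivalent to the new $q_0$ is a copy of a form equivalent to the old $q_0$.

*Phase 1.* Begin by translating $x$ by a power of $y$ whose degree exceeds all degrees in $\Pi$. The following three properties then hold, and we maintain them:

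- all active forms have positive degree;
- $q_0$ has the largest degree among active forms;
- no other form is equivalent to $q_0$.

Suppose that $e=\max_{q\text{ active}}\deg(q-q_0)\ge2$. Among the active forms of least degree, choose $q_*$ maximising $\deg(q_*-q_0)$. Then $\deg(q_0-q_*)=e$. Indeed, this is immediate if all active forms have the same degree, and otherwise $\deg(q_0-q_*)=\deg q_0\ge e$.

Step at $q_*$, using range $[H]$. The new active forms have degrees in $[1,e]$, and the new $q_0$ has degree $e$. The two copies of $q_0$ are inequivalent because $e\ge2$. By (∗), the three properties persist.

Let $\ell_i$ be the number of distinct leading coefficients of active forms of degree $i$. The step lowers $\ell_{\deg q_*}$ by one and preserves $\ell_i$ for $i>\deg q_*$. Hence $(\dots,\ell_2,\ell_1)$ decreases lexicographically, and the phase terminates.

*Phase 2.* Now $\deg(q_0-q)=1$ for every active $q\ne q_0$. Call the coefficient of $y$ in $q_0-q$ the *slope* of $q$. The distinct nonzero slopes form a direction list $v_1,\dots,v_s$.

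For $i=1,\dots,s$, step at an active form of slope $v_i$, with new parameters $n_i^0,n_i^1$ of range $[S]$. This makes the forms of slope $v_i$ passive and preserves the slopes of the other active forms. It replaces each $q\sim q_0$ by $q-q_*+v_in_i^0$ and $q-q_*+v_in_i^1$.

By (∗), after these steps and one more translation of $x$, the average becomes
$$I''=\mathbb E_{t,x}\,F\;\mathbb E_y\,\alpha(t,y)V(y),\qquad F=\prod_\omega f\Big(x+\sum_iv_in_i^{\omega_i}\Big).$$
Here $V(y)$ is a product of factors $\nu(x+q)$ over distinct forms $q$ that all involve $y$.

Let $\Omega$ be $F$ with $\nu$ in place of $f$. By Cauchy–Schwarz, the square of the error made in replacing $V$ by $1$ is at most
$$(\mathbb E\,\Omega)\ \mathbb E_{t,y,y'}\big|\mathbb E_x\,\Omega\,(V(y)-1)(V(y')-1)\big|.$$
This is $o(1)$, by (b) applied to each of the four terms. So (4) gives $|I''|\le\|f\|_{(v_1,\dots,v_s,1)}^{2^s}+o(1)$.

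The sequence of steps depends only on $\Pi$ and $p_0$. Hence so do the list $(v_1,\dots,v_s,1)$ and the number of forms used in (b). ∎

Fix a direction list $\mathbf v$ of length $s\ge1$. Let $\mathcal F$ be the convex hull of the functions
$$\phi(x)=\mathbb E_{h,n}\prod_{\omega\ne0}b_{\omega,h}\Big(x+\sum_i\omega_iv_i(n_i^1-n_i^0)\Big),\qquad b_{\omega,h}:G\to[-1,1].\tag{5}$$
This set is compact, symmetric and contains $1$. Put $\|f\|_*=\max_{\phi\in\mathcal F}\mathbb E f\phi$.

**Lemma 7.** Let $\nu$ be $4^s$-pseudorandom.

1. If $J$ is fixed, $f_j\ge0$ and $\sum_{j\le J}f_j\le\nu$, then there are $g_j\ge0$ with $\sum_jg_j\le1$ and $\|f_j-g_j\|_*=o(1)$.
2. If $|f|\le\nu$ and $\|f\|_*=o(1)$, then $\|f\|_{\mathbf v}=o(1)$.

*Proof of 1.* We first show that, for every fixed $\ell$,
$$\mathbb E(\nu-1)\phi_1\cdots\phi_\ell=o(1)\quad\text{uniformly in }\phi_1,\dots,\phi_\ell\in\mathcal F.\tag{6}$$
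We may assume that each $\phi_l$ has the shape (5), with its own parameters $h_l,n_l$. Put $V_i=\prod_lv_i(h_l)$ and take new parameters $u\in[H]^s$. Translate $x$ by $\sum_iV_iu_i$, and translate $n_{l,i}^1$ by $-u_i\prod_{l'\ne l}v_i(h_{l'})$. The latter shifts have size $H^{O(1)}=o(S)$, so they cost $o(1)$.

After this, a factor $b_{\omega,h_l}$ is independent of $u_i$ whenever $\omega_i=1$. Applying Cauchy–Schwarz once for each $u_i$ removes all these factors. It bounds the $2^s$-th power of the average by
$$\mathbb E\prod_{\omega\in\{0,1\}^s}(\nu-1)\Big(x+\sum_iV_iu_i^{\omega_i}\Big).$$
This is $o(1)$ by (b), with only $2^s$ forms whatever the value of $\ell$. So (6) holds.

Now let $g=(g_j)$ range over the tuples with $g_j\ge0$ and $\sum g_j\le1$. By the minimax theorem,
$$\min_g\sum_j\|f_j-g_j\|_*=\max_{\phi_j\in\mathcal F}\min_g\sum_j\mathbb E(f_j-g_j)\phi_j\le\max_{\phi_j\in\mathcal F}\mathbb E(\nu-1)\max(0,\phi_1,\dots,\phi_J).$$
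Approximate $\max(0,z_1,\dots,z_J)$ uniformly on $[-1,1]^J$ by polynomials. Since $\mathbb E|\nu-1|=O(1)$, (6) shows that the right side is $o(1)$.

*Proof of 2.* Let $T\subseteq\{0,1\}^s\setminus\{0\}$. Suppose that $f_0=f$, that $|f_\omega|\le\nu$ for $\omega\in T$, and that $|f_\omega|\le1$ for the remaining $\omega$. The $f_\omega$ with $\omega\neq0$ may depend on $h$. We show by induction on $|T|$ that $\langle(f_\omega)\rangle_{\mathbf v}=o(1)$. The case $T=\emptyset$ is the hypothesis.

Otherwise pick $\tau\in T$. The average equals $\mathbb E_{h,x}f_\tau\mathcal D$, where
$$\mathcal D(h,x)=\mathbb E_n\prod_{\omega\ne\tau}f_\omega\Big(x+\sum_iv_i(n_i^{\omega_i}-n_i^{\tau_i})\Big).$$
Its square is at most $(1+o(1))\,\mathbb E\,\nu\mathcal D^2$.

The quantity $\mathbb E(\nu-1)\mathcal D^2$ is an average $\langle\cdot\rangle_{(\mathbf v,\mathbf v)}$. It has $\nu-1$ at the vertex $(\tau,\tau)$, the function $f_\omega$ at $(\omega,\tau)$ and $(\tau,\omega)$ for $\omega\ne\tau$, and $1$ elsewhere. By (3) it is $o(1)$. It remains to show that $\mathbb E\mathcal D^2=o(1)$.

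Define $\overline{\mathcal D}$ like $\mathcal D$, with each $f_\omega$ replaced by its majorant $\nu$ or $1$. By (b), $\mathbb E(\overline{\mathcal D}-1)^2=o(1)$. Let $\mathcal D'$ be the truncation of $\mathcal D$ to $[-1,1]$. Then $|\mathcal D|\le\overline{\mathcal D}$ and $|\mathcal D-\mathcal D'|\le|\overline{\mathcal D}-1|$, so
$$\mathbb E\mathcal D^2=\mathbb E\mathcal D'\mathcal D+o(1).$$
Finally, $\mathbb E\mathcal D'\mathcal D$ is the original average with $f_\tau$ replaced by the $1$-bounded function $\mathcal D'$. It is $o(1)$ by induction. ∎

*Proof of Proposition 5.* Take $\mathbf v$ and $m$ from Lemma 6, and increase $m$ to at least $4^s$. Take the $g_j$ from Lemma 7(1). The means agree up to $o(1)$ because $1\in\mathcal F$.

The functions $f_j/2$, $g_j/2$ and $|f_j-g_j|/2$ are bounded by the $m$-pseudorandom function $(1+\nu)/2$. Lemma 7(2) gives $\|f_j-g_j\|_{\mathbf v}=o(1)$. Now replace the factors one at a time, using Lemma 6. ∎

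## 4. Proof of Theorem 3

Let $\mu_i$ be the uniform probability measure on $B_i$. Put $B=\prod_iB_i$ and $\mu=\prod_i\mu_i$. For $i\in[d]$, view a function $F:B\to\mathbb R$ as a kernel on $B_i\times\prod_{j\ne i}B_j$, and define
$$\square_i(F)=\mathbb E_{x,x'\in B_i}\ \mathbb E_{z,z'\in\prod_{j\ne i}B_j}\,F(x,z)F(x',z)F(x,z')F(x',z').$$
This is the sum of the fourth powers of the singular values of the kernel. Therefore
$$\square_i(F)\le\|F\|_{\mathrm{op},i}^2\,\|F\|_{L^2(\mu)}^2\le\|F\|_{L^2(\mu)}^4,\tag{7}$$
where $\|\cdot\|_{\mathrm{op},i}$ is the operator norm of the kernel.

We need a version of Szemerédi's regularity lemma, in the style of [Ta].

**Lemma 8.** Fix $\varepsilon>0$ and a function $\eta:\mathbb N\to(0,1)$. There are $J=O_{d,\varepsilon,\eta}(1)$, partitions of each $B_i$ into $J$ possibly empty cells, and a decomposition
$$1_A=F_{\rm str}+F_{\rm sml}+F_1+\dots+F_d$$
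into $1$-bounded functions on $B$, with the following properties. The function $F_{\rm str}$ is the conditional expectation of $1_A$ on the product partition. Moreover $\|F_{\rm sml}\|_{L^2(\mu)}\le\varepsilon$ and $\square_i(F_i)\le\eta(J)$ for all $i$.

*Proof.* Let $0<\theta<1$, and view $1_A$ as a kernel as above. The squares of its singular values sum to at most $1$, so at most $\theta^{-2}$ singular values exceed $\theta$. The corresponding unit singular functions on $B_i$ are bounded pointwise by $1/\theta$, because the kernel is $1$-bounded.

Partition $B_i$ into $O_\theta(1)$ cells on which each of these functions varies by at most $\theta$. Let $E_i$ be conditional expectation in the $i$-th variable with respect to any refinement of this partition. Treating the large and small singular values separately gives $\|(I-E_i)1_A\|_{\mathrm{op},i}\le2\theta$.

Put $F_i=E_1\cdots E_{i-1}(I-E_i)1_A$. Then $|F_i|\le1$, and $\square_i(F_i)\le4\theta^2$ by (7). Also
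$$1_A=E_1\cdots E_d1_A+\sum_iF_i .$$

Start from the trivial partitions. Given partitions with $J$ cells, refine them as above with $4\theta^2=\eta(J)$, and repeat. By Pythagoras' theorem, within $\lceil\varepsilon^{-2}\rceil$ steps two consecutive conditional expectations of $1_A$ differ by at most $\varepsilon$ in $L^2(\mu)$. Let $F_{\rm str}$ be the coarser one, and let $F_{\rm sml}$ be the finer one minus the coarser one. ∎

The next lemma shows that $\square_i$ controls a single point of a weighted grid. Functions on $B$ are extended by zero to $G^d$.

**Lemma 9.** Fix $\Gamma$ and $0<\rho\le1$. Suppose that $f_i:=\rho(N/|B_i|)1_{B_i}\le\nu_i$, where each $\nu_i$ is $2|\Gamma|$-pseudorandom. Let $0\le\tilde f_{i,a}\le f_i$ for $i\in[d]$ and $a\in\Gamma$. Then for all $\mathbf a\in\Gamma^d$, $F:B\to[-1,1]$ and $l\in[d]$,
$$\Big|\mathbb E_{x\in G^d,\,y}\,F(x+\pi_{\mathbf a}(y))\prod_{i=1}^d\prod_{a\in\Gamma}\tilde f_{i,a}(x_i+\pi_a(y))\Big|\le\square_l(F)^{1/4}+o(1).$$

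*Proof.* Assume $l=1$, and let $a_1,\dots,a_d$ be the rows of $\mathbf a$. Put $\lambda_i=\rho\mu_i$. This measure has density $f_i$ with respect to the uniform probability measure on $G$. For $x\in G$ put
$$\kappa_{i,y}(x)=\prod_{a\in\Gamma\setminus\{a_i\}}\nu_i\big(x+\pi_a(y)-\pi_{a_i}(y)\big).$$
We claim that for any fixed indices $i_1,\dots,i_n$, with repetitions allowed,
$$\int\Big|\mathbb E_y\prod_{j=1}^n\kappa_{i_j,y}(x_j)-1\Big|^2\,d\lambda_{i_1}(x_1)\cdots d\lambda_{i_n}(x_n)=o(1).\tag{8}$$
Indeed, bounding each density $f_i$ by $\nu_i$ and expanding the square gives the upper bound
$$\mathbb E_{y,y'}\prod_j\mathbb E_x\big(\nu_{i_j}\kappa_{i_j,y}\kappa_{i_j,y'}\big)-2\,\mathbb E_y\prod_j\mathbb E_x\big(\nu_{i_j}\kappa_{i_j,y}\big)+\prod_j\mathbb E\nu_{i_j}.$$
Each inner average involves fewer than $2|\Gamma|$ distinct forms. By (b), the expression is $1-2+1+o(1)$, which proves (8).

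Define measures $\sigma_y=\kappa_{1,y}\lambda_1$ and $\sigma_y'=\prod_{i\ge2}(\kappa_{i,y}\lambda_i)$. After translating $x$ by $-\pi_{\mathbf a}(y)$, the average in the lemma becomes
$$\mathbb E_y\iint F(x,z)\,\alpha_y(x)\,\alpha'_y(z)\,d\sigma_y(x)\,d\sigma'_y(z)$$
for some functions $\alpha_y,\alpha'_y$ with values in $[0,1]$.

Two applications of Cauchy–Schwarz bound the integral in absolute value by $m_y^{1/2}Q_y^{1/4}$. Here $m_y$ is the total mass of $\sigma_y\times\sigma_y'$, and
$$Q_y=\int F(x,z)F(x',z)F(x,z')F(x',z')\,d\sigma_y(x)\,d\sigma_y(x')\,d\sigma'_y(z)\,d\sigma'_y(z')\ \ge0 .$$
By (8), we have $\mathbb E_ym_y=\rho^d+o(1)$ and $\mathbb E_yQ_y=\rho^{2d}\square_1(F)+o(1)$. Hölder's inequality in $y$ completes the proof. ∎

*Proof of Theorem 3.* We choose fixed constants in the following order.

1. Take $K$ from Theorem BL for density $\delta/4$ and the maps $t\mapsto t*\mathbf p_j$. Put $\Gamma=[K]^D$.
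2. Take $m\ge2|\Gamma|$ large enough for Proposition 5 with $\Pi=\{\pi_a:a\in\Gamma\}$.
3. By admissibility, take $0<\rho\le1$ and $m$-pseudorandom functions $\nu_i\ge f_i:=\rho(N/|B_i|)1_{B_i}$.
4. Put $\beta=\rho^d\delta/5$, and take $c$ from Lemma 4 for $\Gamma$ and $\beta$.
5. Put $\varepsilon=\delta\beta c/10$ and $\eta(J)=\big(\varepsilon/(dJ^{d|\Gamma|})\big)^4$.

Apply Lemma 8. By splitting into finitely many subsequences, we may assume that $J$ is fixed. Let $B_{i,j}$, $j\in[J]$, be the cells of $B_i$, and put $f_{i,j}=f_i1_{B_{i,j}}$.

Let $\mathcal C\subseteq[J]^d$ index the nonempty product cells on which $F_{\rm str}\ge\delta/2$, and let $A'$ be their union. Since $\int F_{\rm str}\,d\mu\ge\delta$, we have $\mu(A')\ge\delta/2$.

Call a tuple $\chi=(\chi_1,\dots,\chi_d)$ of maps $\Gamma\to[J]$ *good* if $\chi_1(\Gamma)\times\dots\times\chi_d(\Gamma)\subseteq\mathcal C$. Define
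$$\Phi(x,y)=\sum_{\chi\text{ good}}\ \prod_{i=1}^d\prod_{a\in\Gamma}f_{i,\chi_i(a)}(x_i+\pi_a(y)).$$
If $\Phi(x,y)>0$, then the grid at $(x,y)$ lies in $A'$. Also
$$0\le\Phi(x,y)\le\prod_i\prod_af_i(x_i+\pi_a(y)).\tag{9}$$

**Step 1: $\mathbb E\Phi\ge\beta c-o(1)$.** For each $i$, apply Proposition 5 to $(f_{i,j})_j$ to obtain $(g_{i,j})_j$. Define $\Phi'$ like $\Phi$, with $g_{i,j}$ in place of $f_{i,j}$.

For each $\chi$ and $i$, consider the function of $y$ given by $\mathbb E_{x_i}\prod_af_{i,\chi_i(a)}(x_i+\pi_a(y))$. It differs from its counterpart for $g$ by $o(1)$ in $L^1$. Both functions are bounded in every fixed $L^p$, by (b). By interpolation their difference is $o(1)$ in every fixed $L^p$. Taking the product over $i$ and using Hölder's inequality gives
$$\mathbb E\Phi=\mathbb E\Phi'+o(1).$$

Now colour each pair $(i,u)\in[d]\times G$ independently. Give it colour $j$ with probability $g_{i,j}(u)$, and leave it uncoloured with the remaining probability. Let $Y$ be the set of $x\in G^d$ such that $(1,x_1),\dots,(d,x_d)$ are all coloured and their colours form an element of $\mathcal C$. The expected density of $Y$ is
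$$\sum_{(j_1,\dots,j_d)\in\mathcal C}\ \prod_i\mathbb Eg_{i,j_i}=\rho^d\mu(A')+o(1)\ge2\beta .$$
So $Y$ has density at least $\beta$ with probability at least $\beta$. By Lemma 4, the expected proportion of grids contained in $Y$ is at least $\beta c$.

The integers $\pi_a(y)$, $a\in\Gamma$, have size $N^{o(1)}$. They are therefore distinct modulo $N$ for all but $O(1)$ values of $y$. When they are distinct, the probability that $Y$ contains the grid at $(x,y)$ is exactly $\Phi'(x,y)$. Hence $\mathbb E\Phi'\ge\beta c-o(1)$, as required.

**Step 2: $A$ is dense in some grid.** Fix $\mathbf a\in\Gamma^d$. We insert the decomposition of Lemma 8 into $\mathbb E\,\Phi(x,y)1_A(x+\pi_{\mathbf a}(y))$.

- The term $F_{\rm str}$ contributes at least $(\delta/2)\,\mathbb E\Phi$, because $\Phi$ is supported on grids in $A'$.
- The term $F_{\rm sml}$ contributes at most $\varepsilon+o(1)$ in absolute value. This follows from (9), Lemma 9 applied to $|F_{\rm sml}|$, and (7).
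- The terms $F_1,\dots,F_d$ together contribute at most $dJ^{d|\Gamma|}\eta(J)^{1/4}+o(1)=\varepsilon+o(1)$ in absolute value. This follows from Lemma 9 applied to each good $\chi$.

By Step 1, $(\delta/4)\,\mathbb E\Phi\ge5\varepsilon/2-o(1)$. Hence, for large values of the index,
$$\mathbb E\,\Phi(x,y)1_A(x+\pi_{\mathbf a}(y))\ge\frac\delta2\,\mathbb E\Phi-2\varepsilon-o(1)>\frac\delta4\,\mathbb E\Phi .$$
Averaging over $\mathbf a$, we find a pair $(x,y)$ for which the set
$$\{\mathbf a\in[K]^{d\times D}:x+\pi_{\mathbf a}(y)\in A\}$$
has density greater than $\delta/4$.

**Step 3: the configuration.** By the choice of $K$, this set contains $\mathbf b$ and all the $\mathbf b+t*\mathbf p_j$, for some $\mathbf b$ and some $t\in[K]$. Put $x'=x+\pi_{\mathbf b}(y)$. By (2), $A$ contains $x'$ and all the points $x'+P_j(Wty)/W$. Finally $1\le ty\le KM$. ∎

## 5. The sieve, and the proof of Theorem 2

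Suppose that Theorem 2 is false. Then for each $n$ there is a counterexample $A\subseteq\mathcal R_X^d$ with $L=n$, and with $X$ so large that $n\le\log\log X$. Take $n$ as the index, and put
$$w=\log\log\log X,\qquad W=\prod_{p\le w}p,\qquad N=3\lceil X/W\rceil,$$
$$H=\lfloor(\log N)^{\sqrt n}\rfloor,\qquad S=\lfloor(\log N)^{n/4}\rfloor,\qquad M=S^2 .$$
Then $W\to\infty$, $W\le\log N$, and (1) holds for large $n$. In this section $\mu$ is the Möbius function and $\varphi$ is Euler's function.

Fix a smooth real function $\psi$ supported in $[-1,1]$, with $\psi(0)\ne0$ and $\int_0^1\psi'(t)^2\,dt=1$. For fixed $\theta>0$ and $R=N^\theta$, define the Goldston–Pintz–Yıldırım weight
$$\Lambda(a)=\frac{\varphi(W)}W\log R\,\Big(\sum_{u\mid a}\mu(u)\,\psi\Big(\frac{\log u}{\log R}\Big)\Big)^2 .$$
For an integer $\Delta\ne0$, put $\sigma(\Delta)=\sum_{p\mid\Delta,\,p>w}1/p$.

The following computation is that of [GT2, Appendix D] and [He, Section 5], with the primes dividing $\Delta$ treated separately as in [TZ1].

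**Lemma 10.** Fix $l\le1/(10\theta)$. Let $k_1,\dots,k_l$ be distinct integers coprime to $W$, and put $\Delta=\prod_{i<j}(k_i-k_j)$. There is a fixed $C$ such that, uniformly in the $k_j$,
$$\mathbb E_{x\in[N]}\prod_{j=1}^l\Lambda(Wx+k_j)=1+o(1)+O\big(e^{C\sigma(\Delta)}-1\big).$$

*Proof.* Expand the divisor sums. Each of the at most $R^{2l}$ terms restricts $x$ to one residue class or to none. Replacing the proportion of such $x\in[N]$ by their density costs $O(R^{2l}(\log N)^l/N)=o(1)$ in total.

Write $\psi(t)=\int\Psi(\xi)e^{-(1+i\xi)t}\,d\xi$, where $\Psi$ is rapidly decreasing. Put $z_j=(1+i\xi_j)/\log R$ and $z_j'=(1+i\xi_j')/\log R$. By the Chinese remainder theorem, the main term is
$$\Big(\frac{\varphi(W)}W\log R\Big)^l\int\prod_pE_p\ \prod_j\Psi(\xi_j)\Psi(\xi'_j)\,d\xi_j\,d\xi_j',$$
where
$$E_p=\mathbb E_{x\bmod p}\prod_j\Big(1-1_{p\mid Wx+k_j}\big(p^{-z_j}+p^{-z_j'}-p^{-z_j-z_j'}\big)\Big).$$
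For $p\le w$ we have $E_p=1$. For $p>w$, each event $p\mid Wx+k_j$ has probability $1/p$, and these events are disjoint unless $p\mid\Delta$. Put
$$E_p'=\prod_j\frac{(1-p^{-1-z_j})(1-p^{-1-z_j'})}{1-p^{-1-z_j-z_j'}} .$$
Then $E_p/E_p'=1+O(p^{-2})+O(1_{p\mid\Delta}/p)$ for $p>w$. Hence, uniformly in the $\xi_j$ and $\xi'_j$,
$$\prod_pE_p=\big(1+o(1)+O(e^{C\sigma(\Delta)}-1)\big)\prod_{p>w}E_p' .$$

Suppose that all $|\xi_j|,|\xi_j'|\le\sqrt{\log R}$. Since $\zeta(1+z)\sim1/z$ as $z\to0$,
$$\Big(\frac{\varphi(W)}W\log R\Big)^l\prod_{p>w}E'_p=(1+o(1))\prod_j\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'} .$$
Outside this range the left side is at most $(\log R)^{O(1)}$, so the rapid decay of $\Psi$ makes its integral negligible. The lemma now follows from the absolutely convergent identity
$$\iint\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,\Psi(\xi)\Psi(\xi')\,d\xi\,d\xi'=\int_0^\infty\psi'(t)^2\,dt=1.\qquad∎$$

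**Lemma 11.** Let $\Delta$ be a nonzero form. Then $\Pr(\Delta=0)=O(1/H)$, and for every fixed $C>0$,
$$\mathbb E\,1_{\Delta\ne0}\big(e^{C\sigma(\Delta)}-1\big)=o(1).$$

*Proof.* View $\Delta$ as a polynomial in the parameters. Since $W\to\infty$, one of its coefficients, $\Delta_0$, is a nonzero integer of size $W^{O(1)}=e^{O(w)}$. The Schwartz–Zippel lemma gives $\Pr(\Delta=0)=O(1/H)$. It also gives $\Pr(p\mid\Delta)=O(1/p)$ for $p\le H$ with $p\nmid\Delta_0$, because each parameter takes each residue modulo $p$ with probability at most $2/p$.

Suppose $\Delta\ne0$. At most $O(w/\log w)$ primes $p>w$ divide $\Delta_0$, and they contribute $O(1/\log w)=o(1)$ to $\sigma(\Delta)$. Since $|\Delta|\le N$, the primes $p>H$ contribute $O(H^{-1}\log N)=o(1)$.

Let $\mathcal P$ be the set of remaining primes counted by $\sigma(\Delta)$. By telescoping and Mertens' theorem,
$$\exp\Big(C\sum_{p\in\mathcal P}\frac1p\Big)-1\le\sum_{p\in\mathcal P}\frac Cp\exp\Big(C\sum_{p'\le p}\frac1{p'}\Big)\ll\sum_{p\in\mathcal P}\frac{(\log p)^C}p .$$
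The expectation of the last sum is $\ll\sum_{p>w}(\log p)^C/p^2=o(1)$. ∎

Call an integer $b\in(-W,0]$ *eligible* if $b+\tau$ is coprime to $W$ for all $\tau\in\mathcal T$. Identify $G$ with $[N]$.

**Lemma 12.** If $b$ is eligible and $\theta\le1/(10mr)$, then
$$\nu_b(x)=\prod_{\tau\in\mathcal T}\Lambda(Wx+b+\tau)$$
is $m$-pseudorandom.

*Proof.* For $a\ne0$, the weight $\Lambda(a)$ is $O(\log N)$ times the square of the number of divisors of $a$. So (a) follows from Hölder's inequality, the standard moment bounds for the divisor function, and $W\le\log N$.

For (b), let $q_1,\dots,q_l$ be distinct forms with $l\le m$, and put $Z=\mathbb E_x\prod_i\nu_b(x+q_i)$. The values of the $q_i$ are $N^{o(1)}$, and so are the relevant values of $\Lambda$, by the divisor bound. Hence wrap-around modulo $N$ affects $Z$ by $o(1)$, uniformly in the parameters.

Apply Lemma 10 to the $lr$ integers $Wq_i+b+\tau$. Their differences $W(q_i-q_{i'})+\tau-\tau'$ are nonzero forms, so their product $\Delta$ is a nonzero form. When $\Delta\ne0$ we obtain, for each fixed $j\ge1$,
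$$|Z-1|^j\ll o(1)+e^{jC\sigma(\Delta)}-1 .$$
When $\Delta=0$, property (a) gives $|Z-1|^j\le(\log N)^{O(1)}=o(H)$. Lemma 11 now yields $\mathbb E|Z-1|^j=o(1)$. ∎

*Proof of Theorem 2.* Put $\Theta=\big(\frac{\varphi(W)}W\log N\big)^r$. Every element of $\mathcal R_X$ is congruent modulo $W$ to an eligible $b$. The number of eligible $b$ is
$$\prod_{p\le w}\big(p-|\mathcal T\bmod p|\big)\ll W\Big(\frac{\varphi(W)}W\Big)^r .$$
By the pigeonhole principle, there is $b=(b_1,\dots,b_d)$ with eligible entries such that
$$A_b=\{x\in[N/3]^d:Wx+b\in A\}$$
has size $\gg(N/\Theta)^d$. Put $B_i=\{x\in[N/3]:Wx+b_i\in\mathcal R_X\}$, so that $A_b\subseteq\prod_iB_i$.

For fixed $m$, take $\theta=\min(\gamma,1/(10mr))$. Then $R\le X^\gamma$, so for $x\in B_i$ only the divisor $1$ contributes to the sums defining $\nu_{b_i}(x)$. Thus
$$\nu_{b_i}=(\theta\psi(0)^2)^r\,\Theta\quad\text{on }B_i.\tag{10}$$
Taking $m=1$ and using $\mathbb E\nu_{b_i}=1+o(1)$ gives $|B_i|\ll N/\Theta$. Together with the lower bound for $|A_b|$, this shows that $|B_i|\asymp N/\Theta$ for all $i$. It also shows that the relative density of $A_b$ in $\prod_iB_i$ is at least a fixed positive constant. By (10) and Lemma 12, every $B_i$ is admissible.

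Theorem 3 now gives $x\in A_b$ and $1\le y=O(M)$ such that $x+P_j(Wy)/W\in A_b$ modulo $N$ for all $j$. The shifts have size $N^{o(1)}$ and $A_b\subseteq[N/3]^d$, so these inclusions hold in $\mathbb Z^d$. Hence
$$(Wx+b)+P_j(Wy)\in A\qquad(1\le j\le k).$$
For large $n$ we have $Wy=O(WM)\le(\log X)^n$. The $k$ points are distinct, because $Wy\to\infty$. This contradicts the choice of $A$, and proves Theorems 2 and 1. ∎
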